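\documentclass[reqno]{amsart}

\usepackage[hmargin=30mm,vmargin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Af}{\mathbb{A}_{f}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\FF}{\mathfrak{F}}
\newcommand{\ul}{\underline}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Or}{O}
\DeclareMathOperator{\GO}{GO}
\DeclareMathOperator{\GSO}{GSO}
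\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\tor}{tor}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Modularity and Vanishing of 0-Cycles]{Modularity and Vanishing of 0-Cycles on Hilbert Modular Surfaces of Arbitrary Level}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
On a Hilbert modular surface of any discriminant and level, take any complex point of a modular curve. We prove that its Hecke translates are the Fourier coefficients of a Hilbert cusp form with values in the Chow group. We deduce that the special 0-cycles of degree zero are rationally trivial on every non-compact orthogonal Shimura variety whose dimension exceeds the Witt index, as the Beilinson--Bloch conjecture predicts.
\end{abstract}

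\maketitle

\section{Introduction}

\subsection{Special 0-Cycles and the Beilinson--Bloch Conjecture}

Let $X$ be a non-compact connected Shimura variety, attached to an even lattice in a rational quadratic space $V$ of signature $(n,2)$ and to a congruence subgroup of its stable orthogonal group. By work of Borcherds \cite{Bo}, Zhang \cite{Zh}, and Bruinier and Raum \cite{BR}, Kudla's special cycles on $X$ form Siegel modular forms with values in the Chow groups.

Bruinier, Rosu, and Zemel \cite{BRZ} carried the case of 0-cycles over to a smooth toroidal compactification $X^{\tor}$. By a theorem of Ma \cite{M}, the points of $X^{\tor}$ above the 0-dimensional cusps all have one class $[s]$. They set $Z^{\circ}(T,\ul{\mu})=Z(T,\ul{\mu})-\deg Z(T,\ul{\mu})[s]$ and showed that
\[
F^{\circ}(\tau)=\sum_{T,\ul{\mu}}Z^{\circ}(T,\ul{\mu})\,q^{T}\mathfrak{e}_{\ul{\mu}}
\]
is a Siegel modular form of degree $n$ and weight $1+\frac{n}{2}$ with values in $\CH^{n}(X^{\tor})_{\CC}$. They also pointed out the following consequence of the Beilinson--Bloch conjecture, singling out Hilbert modular surfaces as the classical open case.

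\begin{conj} \label{conj}
If $n$ is larger than the Witt index of $V$, then $F^{\circ}=0$.
\end{conj}

The relations behind these modularity theorems all come from Borcherds products, so they concern divisors on Shimura subvarieties. Once a Shimura datum is indefinite at two real places, the special cycles are no longer divisors. Their modularity in cohomology is due to Kudla and Millson \cite{KM}, and Kudla \cite{Ku3} deduced modularity in the Chow group from the Beilinson--Bloch conjecture. The basic example is the series of Hecke correspondences on a Hilbert modular surface. The loci of abelian varieties containing an elliptic curve present the same difficulty. Greer and Lian conjectured their modularity (see the survey \cite{GT}), and it is known in cohomology by \cite{GGI} and \cite{Y}. For Heegner cycles on Kuga--Sato varieties, modularity in the Chow group was recently proved by Du \cite{D}.

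In this paper we prove, unconditionally, the modularity of the Hecke series at all points of all modular curves on a Hilbert modular surface. The new relations that this gives are enough to settle Conjecture \ref{conj}.

\subsection{The Results}

Let $F$ be a real quadratic field, $\Gamma\subseteq\SL_{2}(F)$ a torsion-free congruence subgroup, and $X_{\Gamma}=\Gamma\backslash\HH^{2}$. Take $y\in\HH$, embedded diagonally in $\HH^{2}$. For a left $\Gamma$-invariant Schwartz function $\varphi\in\cS(M_{2}(F\otimes\Af))$ and a totally positive $\nu\in F$, set
\[
Z_{y}(\nu,\varphi)=\sum_{x\in\Gamma\backslash M_{2}(F),\ \det x=\nu}\varphi(x)\,[xy]\in\CH_{0}(X_{\Gamma})_{\CC}.
\]

\begin{thm} \label{modthm}
For all $F$, $\Gamma$, $\varphi$, and $y$, the series $\sum_{\nu\gg0}Z_{y}(\nu,\varphi)q^{\nu}$ is a Hilbert cusp form of weight $(2,2)$ with values in $\CH_{0}(X_{\Gamma})_{\CC}$. As a function of $\varphi$, it is equivariant for the Weil representation of $\SL_{2}(F)$ attached to $(M_{2}(F),\det)$.
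\end{thm}

As usual, this is a statement about the image of the series under each linear functional. The point $y$ need not be special, or even correspond to an algebraic point. Thus Theorem \ref{modthm} gives, along a dense union of curves, the relations among Hecke operators that Bloch's conjecture predicts on the whole surface. If $y$ generates an imaginary quadratic field $K$, then $M_{2}(F)$ is a Hermitian plane over $KF$ of signature $(1,1)$ at both real places, and the $Z_{y}(\nu,\varphi)$ are its special cycles.

\begin{thm} \label{vanthm}
Conjecture \ref{conj} holds at every level. That is, if $n\geq3$, or if $n=2$ and $V$ has Witt index $1$, then $Z^{\circ}(T,\ul{\mu})=0$ in $\CH^{n}(X^{\tor})_{\QQ}$ for all $T$ and $\ul{\mu}$.
\end{thm}

We do not obtain the Beilinson--Bloch conjecture for arbitrary algebraic points, nor Theorem \ref{modthm} for points off the modular curves.

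Theorem \ref{modthm} grows out of one rational equivalence: the class of $\cA_{1}\times\cA_{3}$ in the moduli space $\cA_{4}$ of abelian fourfolds is tautological. In the spirit of the embedding trick of Borcherds, we restrict this relation to all products of a Siegel threefold with two modular curves. This bounds the vanishing order of our series after multiplication by modular functions. Letting the level grow, we find that the series span a finite-dimensional space over the field of modular functions, and we show that such a space is forced to be modular. Bounds on vanishing orders are the main tool of \cite{BR}, and the passage from a finiteness condition to modularity is modelled on Zhu's theorem \cite{Zhu}.

For Theorem \ref{vanthm}, a non-zero special 0-cycle on a Hilbert modular surface would produce a Siegel form of weight 2 that is a theta lift at every place. This alone does not make it a global theta lift. Theorem \ref{modthm} supplies the missing pole of the $L$-function, and the product formula for Hasse invariants then gives a contradiction.

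\subsection{Structure of the Paper}

Section \ref{Formal} contains two modularity criteria for formal $q$-expansions. Section \ref{Geom} constructs the rational equivalences. Theorem \ref{modthm} is proved in Section \ref{HilbMod} and Theorem \ref{vanthm} in Section \ref{Van}. Appendix \ref{Rigid} proves the rigidity statement on which Section \ref{Formal} rests. Chow groups have complex coefficients, and when the level varies we take the direct limit under pullback.

\section{Formal Modular Forms \label{Formal}}

\subsection{Basic Definitions}

In this section $F$ is $\QQ$ or a real quadratic field, of degree $d$ and with ring of integers $\OO$. A \emph{$q$-series} is a formal sum $\sum c(\nu)q^{\nu}$, where $q^{\nu}=e^{2\pi i\tr\nu z}$ and $\nu$ runs over the totally non-negative elements of some lattice in $F$. The upper triangular matrices $\beta\in\SL_{2}(F)$ act on $q$-series, and on their quotients, by the slash operator of parallel weight $k$.

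A \emph{formal form} of weight $k$ and level $N$ is a function $f$ on $\SL_{2}(F)/\Gamma(N)$, with values in quotients of $q$-series, such that $f(\beta\gamma)=f(\gamma)|_{k}\beta^{-1}$. It is \emph{regular} if its values are $q$-series. Formal forms can be multiplied, and $\SL_{2}(F)$ acts on them by $(gf)(\gamma)=f(\gamma g)$. We identify a meromorphic modular form $h$ with $\gamma\mapsto h|_{k}\gamma^{-1}$.

For $F=\QQ$, let $E_{2}$ be the formal form of weight 2 and level 1 whose value at $1$ is the usual series. Each $gE_{2}-E_{2}$ is a modular form. We call $f$ \emph{quasimodular} if it is a polynomial of degree at most 2 in $E_{2}$ whose coefficients are holomorphic modular forms.

The letter $S$ denotes a finite set of primes containing 2 and 3. A form has \emph{level in $S$} if its level is a product of powers of primes from $S$. We put $\OO_{S}=\OO[1/S]$, and write $\FF_{S}$ for the field of modular functions of level in $S$. The \emph{rank} of a space of formal forms of level in $S$ is the dimension of its $\FF_{S}$-span. The next result is proved in Appendix \ref{Rigid}.

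\begin{prop} \label{rigid}
Let $f$ be a formal form of weight $k$. Assume that, for every large $S$, it lies in an $\SL_{2}(\OO_{S})$-stable space of finite rank consisting of regular forms of level in $S$. Then each $f(\gamma)$ converges near the cusp $\infty$ and extends meromorphically to $\HH^{d}$. There are meromorphic functions $c_{a}$ for $a\in\ZZ_{\geq0}^{d}$, almost all zero, such that for every $\gamma\in\SL_{2}(F)$ we have
\begin{equation} \label{poly}
\big(f(\gamma)|_{k}\gamma\big)(z)=\sum_{a}c_{a}(z)\prod_{j=1}^{d}(z_{j}-x_{j})^{-a_{j}},\qquad x=\gamma^{-1}\infty.
\end{equation}
If $F=\QQ$, then $f$ is a polynomial in $E_{2}$ whose coefficients are meromorphic modular forms.
\end{prop}

\subsection{A Criterion over $\QQ$}

Let $F=\QQ$. For $\gamma\in\SL_{2}(\ZZ)$, the least exponent in $f(\gamma)$ is the order of $f$ at the corresponding cusp, and $\ord f$ is the minimum of these orders. Let $\Tr f$ be the average of $f(\gamma)$ over $\SL_{2}(\ZZ)/\Gamma(N)$.

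\begin{prop} \label{critQ}
For large $S$, let $\cM_{S}$ be an $\SL_{2}(\ZZ[1/S])$-stable space of regular formal forms of weight $4$ and level in $S$, increasing with $S$. Assume that for each $S$ there is an integer $n_{0}\geq1$ with the following property: no series $\sum_{i}\Tr(f_{i}h_{i})$, with $f_{i}\in\cM_{S}$ and with cusp forms $h_{i}$ of weight $4$ and level in $S$, has order exactly $n_{0}$. Then every element of every $\cM_{S}$ is quasimodular.
\end{prop}

\begin{proof}
Fix $S$, and let $\mathcal{U}$ consist of the $u\in\FF_{S}$ that are holomorphic on $\HH$ and satisfy $\ord u\geq-\frac{1}{8}$. We claim that the orders of the non-zero sums $G=\sum f_{i}u_{i}$, with $f_{i}\in\cM_{S}$ and $u_{i}\in\mathcal{U}$, have an upper bound $\mu_{0}$ independent of their level.

Suppose that $\mu=\ord G$ is large. After a translation by $\SL_{2}(\ZZ)$, it is attained at $\infty$. Consecutive integers of the form $2^{a}3^{b}$ have ratios tending to 1, so there is such an integer $t\geq4$ with
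\[
\tfrac{1}{100}<\varepsilon:=n_{0}-\mu/t^{2}<\tfrac{1}{50}.
\]
For $g=\operatorname{diag}(t,t^{-1})$, the form $gG$ has order $\mu/t^{2}$ at $\infty$ and at least this order at all other cusps. Let $w_{c}$ be the order of $g\Delta$ at the cusp $c$, where $\Delta$ is the discriminant form. Then $gu_{i}$ has order at least $-w_{c}/8$ at $c$, and $w_{\infty}/8=1/(8t^{2})<\varepsilon$.

Take a large common level $N$ in $S$, and let $I$ be the degree of $X(N)\to X(1)$. There are $I/N$ cusps, and $\sum_{c}Nw_{c}=I$. The bundle of forms of weight 4 has degree $I/3$, the canonical bundle has degree $I/6-I/N$, and
\[
\tfrac{I}{3}-I\big(\varepsilon+\tfrac{1}{8}\big)-\tfrac{I}{N}-1>\tfrac{I}{6}-\tfrac{I}{N}.
\]
By Riemann--Roch there is a form $h$ of weight 4 with order exactly $\varepsilon$ at $\infty$ and order greater than $\varepsilon+w_{c}/8$ at every other cusp $c$. The products $h\cdot gu_{i}$ are then cusp forms, while $\Tr(gG\cdot h)$ has order exactly $n_{0}$. This contradiction proves the claim.

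If $8\mid N$, the elements of $\mathcal{U}$ of level $N$ form a space of dimension at least $I/24$. By the claim, the sums $G$ of level $N$ form a space of dimension at most $(\mu_{0}+2)I$. Hence $\cM_{S}$ has rank at most $24(\mu_{0}+2)$, and it is finite-dimensional at each level. By Proposition \ref{rigid}, any $f\in\cM_{S}$ equals $\sum_{j\leq e}v_{j}E_{2}^{j}$ with meromorphic modular forms $v_{j}$ of weight $4-2j$.

It remains to exclude poles. Let $f$ have level $N$, let $\ell\equiv1\bmod N$ be prime, and let $T$ be the Hecke operator of $\operatorname{diag}(\ell,\ell^{-1})$. Working in $\cM_{S\cup\{\ell\}}$, we see that the $T^{i}f$ span a finite-dimensional space. The leading coefficient in $E_{2}$ is equivariant, so the same holds for the $T^{i}v_{e}$.

Now $T$ multiplies the order of a pole at a cusp by $\ell^{2}$, so $v_{e}$ has no such pole. Suppose that $v_{e}$ has poles in $\HH$, with largest imaginary part $Y$. Choose $\ell$ so that no two poles that are distinct modulo $N$ differ by an element of $N\ZZ[1/\ell]$. Then the highest pole of $T^{i}v_{e}$ has imaginary part $\ell^{2i}Y$, which is again impossible. Thus $v_{e}$ is holomorphic, and $e\leq2$. The $T^{i}(v_{e}E_{2}^{e})$ also span a finite-dimensional space, so we may subtract $v_{e}E_{2}^{e}$ and repeat. This proves the proposition.
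\end{proof}

\begin{lem} \label{wronski}
A non-zero quasimodular form $f$ of weight $k$ satisfies $\ord f\leq k/4$.
\end{lem}

\begin{proof}
For $E_{2}$, the left hand side of \eqref{poly} is $E_{2}(\tau)+\frac{6}{\pi i(\tau-x)}$. So for $f$, its product with $(\tau-x)^{2}$ is a quadratic polynomial in $x$. The three coefficients form a vector-valued form of weight $k-2$ for the symmetric square of the standard representation. That representation is irreducible, so they are linearly independent, and their Wronskian is a non-zero modular form of weight $3k$. At any cusp, the coefficient of $x^{2}$ is the expansion of $f$, and the other two grow at most polynomially in $\tau$. So the Wronskian has order at least $\ord f$ at every cusp, and the valence formula proves the lemma.
\end{proof}

\subsection{A Criterion over Real Quadratic Fields}

Let $F$ be real quadratic of discriminant $D$. For $\lambda\gg0$ define $\iota_{\lambda}:\SL_{2}(\QQ)\to\SL_{2}(F)$ by $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\mapsto\left(\begin{smallmatrix}a&b\lambda\\c/\lambda&d\end{smallmatrix}\right)$. A regular form $f$ of weight $k$ restricts to the regular form $(\iota_{\lambda}^{*}f)(\gamma)=f(\iota_{\lambda}\gamma)(\lambda\tau)$ of weight $2k$.

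\begin{prop} \label{critF}
Let $\cM$ be an $\SL_{2}(F)$-stable space of regular formal forms of weight $2$ without constant terms. If $\iota_{\lambda}^{*}f$ is quasimodular for all $f\in\cM$ and $\lambda\gg0$, then $\cM$ consists of Hilbert cusp forms.
\end{prop}

\begin{proof}
Let $\|\gamma\|$ be the inverse of the norm of the ideal generated by the bottom row of $\gamma$. Consider a non-zero sum $G=\sum f_{i}A_{i}$, with $f_{i}\in\cM$ and with Hilbert cusp forms $A_{i}$ of weight 4. Let $B$ be the minimum of $\Nm(\nu)\|\gamma\|^{2}$ over all $\gamma$ and all exponents $\nu$ occurring in $G(\gamma)$. We claim that $B$ is bounded in terms of $F$ alone.

The minimum is attained at some $(\gamma_{0},\nu_{0})$, with $\gamma_{0}$ in one of finitely many fixed cosets of $\SL_{2}(\OO)$. Replace $G$ by $\gamma_{0}G$. Then $\Nm(\nu)\|\gamma\|^{2}\geq c_{1}B$ for all exponents, where $c_{1}>0$ depends only on $F$. Moreover, $\nu_{0}$ has least norm among the exponents of $G(1)$, and $\Nm(\nu_{0})\asymp B$. Passing to a combination of translates by $\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$ with $b\in\OO$, we may also assume that $G(1)$ is supported on $\nu_{0}+\OO/\sqrt{D}$.

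Fix a small $\varepsilon>0$. For large $B$ there is a primitive $\lambda\gg0$ in $\OO$, of norm $\ell$, with
\[
\varepsilon^{2}B\leq\ell\leq2\varepsilon^{2}B,\qquad|\lambda\nu_{0}-\lambda'\nu_{0}'|<\ell/\sqrt{D}.
\]
Indeed, up to a unit these conditions define a region that contains a disc of radius $\gg_{\varepsilon}\sqrt{B}$ at distance $O(\sqrt{B})$ from the origin. The other elements of $\nu_{0}+\OO/\sqrt{D}$ with the same value of $\tr\lambda\nu$ are $\nu_{0}+j\lambda'/\sqrt{D}$ with $j\neq0$. They have smaller norm than $\nu_{0}$, because $4\ell\Nm(\nu)=(\tr\lambda\nu)^{2}-(\lambda\nu-\lambda'\nu')^{2}$. So they do not occur, and $\iota_{\lambda}^{*}G$ is a non-zero quasimodular form of weight 12.

For $\gamma\in\SL_{2}(\ZZ)$ we have $\|\iota_{\lambda}\gamma\|\leq\ell$. Hence every exponent of $G(\iota_{\lambda}\gamma)$ satisfies
\[
\tr\lambda\nu\geq2\sqrt{\ell\Nm(\nu)}\geq2\sqrt{c_{1}B/\ell}\geq\sqrt{2c_{1}}/\varepsilon.
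\]
For small $\varepsilon$ this contradicts Lemma \ref{wronski}, and the claim follows.

Let $I$ be the index of $\Gamma(N)$ in $\SL_{2}(\OO)$, and $u$ the index in $\OO^{\times}$ of the units congruent to 1 modulo $N$. There are $O(I/N^{2}u)$ cusps of level $N$. At each of them there are $O(N^{2}u)$ exponents of bounded norm modulo the stabilizer. By the claim, the sums $G$ of level $N$ form a space of dimension $O(I)$. The cusp forms of weight 4 and level $N$ form a space of dimension $\gg I$ (see \cite{Fr1}). So the elements of $\cM$ of level in $S$ have finite rank, and Proposition \ref{rigid} applies to every $f\in\cM$.

Each $f(\gamma)$ is holomorphic near the cusp, and its restriction to each line $\lambda\tau+b$ with $\lambda,b\in F$ is holomorphic. Suppose that it has a polar divisor, and take a general point of that divisor. This point lies on a line $\lambda\tau+b$ with $\lambda\in\RR_{>0}^{2}$ and $b\in\RR^{2}$. The line runs into the cusp, so it is not contained in the divisor. Nearby lines with $\lambda,b\in F$ then meet the divisor near that point, which is a contradiction. Hence the $c_{a}$ in \eqref{poly} are holomorphic.

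If $a$ is maximal with $c_{a}\neq0$, then $c_{a}$ is a holomorphic Hilbert modular form of weight $(2-2a_{1},2-2a_{2})$. Such a weight is either positive in both entries or zero \cite{Fr1}. So either $a=(0,0)$, or $a=(1,1)$ and $c_{11}$ is a non-zero constant. In the second case the transformation law of \eqref{poly} shows that
\[
\eta=\Big(c_{10}+\frac{c_{11}}{z_{2}-\overline{z}_{2}}\Big)dz_{2}
\]
is invariant under $\Gamma(N)$. On a general complete curve in $\Gamma(N)\backslash\HH^{2}$, the form $d\eta$ is a non-zero multiple of the hyperbolic area form in $z_{2}$. This contradicts Stokes' theorem. Therefore $f(\gamma)|_{2}\gamma$ is independent of $\gamma$, which proves the proposition.
\end{proof}

\section{Elliptic Curves in Abelian Varieties \label{Geom}}

\subsection{A Relation on $\cA_{4}$}

Write $\lambda_{i}$ for the Chern classes of the Hodge bundle $\mathbb{E}$. Whether $[\cA_{1}\times\cA_{g-1}]$ is tautological is studied in \cite{COP}. We need the case $g=4$, and we obtain it by Mumford's method \cite{Mu} for the singularities of theta divisors.

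\begin{lem} \label{A4}
In $\CH^{3}(\cA_{4})$, the class $[\cA_{1}\times\cA_{3}]$ is a linear combination of $\lambda_{1}^{3}$ and $\lambda_{3}$.
\end{lem}

\begin{proof}
The closure $\mathcal{J}$ of the Jacobian locus is the divisor of the Schottky form. It is the union of the moduli space of curves of genus 4 with the images of $\cA_{1}\times\cA_{3}$ and $\cA_{2}\times\cA_{2}$, which have dimensions 7 and 6. By Faber \cite{Fa}, the group $\CH^{2}$ of that moduli space is spanned by $\lambda_{1}^{2}$. Hence the kernel of the restriction from $\CH^{3}(\cA_{4})$ to $\cA_{4}\setminus\mathcal{J}$ is spanned by $\lambda_{1}^{3}$ and $[\cA_{1}\times\cA_{3}]$. The classes $\lambda_{1}^{3}$ and $\lambda_{3}$ are linearly independent \cite{G1}. So it suffices to show that $\lambda_{3}$ lies in this kernel.

Work on a level cover of $\cA_{4}\setminus\mathcal{J}$, with universal family $\pi$ and a symmetric theta divisor. As $\lambda_{1}=0$ here, the class $t$ of this divisor is trivial along the torsion sections. Multiplication by 2 then shows that $\pi_{*}t^{j}=0$ for $j\neq4$, while $\pi_{*}t^{4}=24$. The fiberwise 1-jet of the theta function is a section of an extension of $\OO(t)$ by $\mathbb{E}\otimes\OO(t)$. Outside $\mathcal{J}$, all singular points of a theta divisor in dimension 4 are 2-torsion points, by Beauville \cite[\S7]{Be}. So the top Chern class of this extension is annihilated by $t$, and
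\[
0=\pi_{*}\Big(t^{2}\cdot t\sum_{i=0}^{4}\lambda_{i}t^{4-i}\Big)=24\lambda_{3}.
\]
This proves the lemma.
\end{proof}

\subsection{Cycles and the Weil Representation}

Let $H=\QQ^{2}$ be the standard symplectic plane, and let $Y$ denote its open modular curves of torsion-free level. For a rational symplectic space $(W,\psi)$, let $\HH_{W}$ be its Siegel space and $X_{W}$ the quotients by torsion-free congruence subgroups. The space $V_{W}=\Hom(H,W)$ carries the quadratic form $Q(x)=\psi(xe_{1},xe_{2})$, and non-zero morphisms of Hodge structures have $Q(x)>0$. Let $D_{x}\subseteq\HH\times\HH_{W}$ be the locus where $x$ is such a morphism. For $m>0$ and $\varphi\in\cS(V_{W}):=\cS(V_{W}(\Af))$, the sum
\[
Z(m,\varphi)=\sum_{Q(x)=m}\varphi(x)D_{x}
\]
descends to a cycle on $Y\times X_{W}$ that is finite over $X_{W}$. Let $P(m,\varphi)$ be its pushforward to $X_{W}$. Here and below, a pushforward along a modular curve is divided by the index of its group in $\SL_{2}(\ZZ)$, which makes it independent of the level.

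Thus $P(m,\varphi)$ is a combination of the loci $D_{\Pi}=\HH_{\Pi}\times\HH_{\Pi^{\perp}}$ for symplectic planes $\Pi\subseteq W$, and it is unchanged when $\SL(H)(\Af)$ acts on $\varphi$. If $M\subseteq W$ is a unimodular lattice of rank $2g$ and $\varphi_{M}$ is the characteristic function of $\Hom(\ZZ^{2},M)\otimes\widehat{\ZZ}$, then $P(1,\varphi_{M})$ is a multiple of the pullback of $\cA_{1}\times\cA_{g-1}$.

Let $U=H\otimes H$ be the split quadratic space of dimension 4, with its even unimodular lattice $L=\ZZ^{2}\otimes\ZZ^{2}$. The group $\GSO(U)$ consists of pairs $(g_{1},g_{2})\in\GL_{2}^{2}$ modulo the scalars $(z,z^{-1})$, and $\SO(U)$ is given by $\det g_{1}\det g_{2}=1$. The group $\Or(L_{p})$ is generated by $\SO(L_{p})$ and the involution $w_{p}$ that exchanges the two factors. The space $\cS(V_{W})$ is a model of the Weil representation of $\Sp(W)\times\Or(U)$. In this model the first $\SL_{2}$ acts as $\SL(H)$, and the second acts by the Weil representation of $(V_{W},Q)$.

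The following lemma is a case of a theorem of Howe \cite{H}. We give a proof that includes the prime 2.

\begin{lem} \label{howe}
The $\Or(\widehat{L})$-invariants in $\cS(V_{W})$ are spanned by the functions $\varphi_{M}$.
\end{lem}

\begin{proof}
We work at a prime $p$, in the model $\cS(\Hom(\QQ_{p}^{g},U_{p}))$, where $\Or(U_{p})$ acts linearly. We must show that an invariant $\phi$ lies in the $\Sp(W_{p})$-span of the characteristic function of $L_{p}^{g}$. After a dilation, $\phi$ is $L_{p}^{g}$-periodic. For $\Lambda\subseteq\ZZ_{p}^{g}$ of finite index, let $\Omega_{\Lambda}$ be the set of $x$ with $\ZZ_{p}^{g}\cap x^{-1}L_{p}=\Lambda$. By the action of $\GL_{g}$ and inclusion--exclusion, the span contains the characteristic function of $\Omega_{\Lambda}$. By the action of the unipotent radical, the span is stable under multiplication by locally constant functions of the Gram matrix. So it suffices to show that $\phi$ is such a function on each $\Omega_{\Lambda}$.

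Choose a basis with $\Lambda=\bigoplus\ZZ_{p}p^{a_{i}}e_{i}$, and let $a\geq\max a_{i}$. For $x\in\Omega_{\Lambda}$, the vectors $p^{a_{i}}x(e_{i})$ with $a_{i}>0$ are independent modulo $pL_{p}$. Let $x'\in\Omega_{\Lambda}$ have a Gram matrix close to that of $x$. By Witt's theorem over $\ZZ/p^{a}\ZZ$ (see \cite[\S4]{Kn}) and the smoothness of $\Or(L)$, an element of $\Or(L_{p})$ takes these vectors to those of $x'$ modulo $p^{a}$. It takes $x$ into $x'+L_{p}^{g}$, so $\phi(x)=\phi(x')$. This proves the lemma.
\end{proof}

\subsection{Restriction to Products}

Now let $\dim W=4$, and let $H'$ and $H''$ be copies of $H$, with modular curves $Y'$ and $Y''$. For $\varphi\in\cS(V_{W})$, $\varphi'\in\cS(V_{H'})$, $\varphi''\in\cS(V_{H''})$, $\delta\in\CH_{0}(Y)$, and $\delta'\in\CH_{0}(Y')$, define
\begin{align*}
\Theta(\varphi,\delta)&=\sum_{m>0}Z(m,\varphi)_{*}\delta\cdot q^{m},\qquad
\theta(\varphi',\delta')=\sum_{m>0}Z(m,\varphi')^{*}\delta'\cdot q^{m},\\
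E(\varphi'')&=\varphi''(0)-24\sum_{m>0}\int_{\SL_{2}(\Af)}\varphi''(ux_{m})\,du\cdot q^{m}.
\end{align*}
Here $Q(x_{m})=m$, and $\SL_{2}(\widehat{\ZZ})$ has volume 1. The coefficients lie in $\CH^{2}(X_{W})$, $\CH_{0}(Y)$, and $\CC$ respectively. Put $\widetilde{W}=W\oplus H'\oplus H''$, and define $R(\Phi,\delta')$ for $\Phi\in\cS(V_{\widetilde{W}})$ by linearity and
\[
R(\varphi\otimes\varphi'\otimes\varphi'',\delta')=\Theta\big(\varphi,\theta(\varphi',\delta')\big)\,E(\varphi'').
\]
This series is unchanged when $\SL(H)(\Af)$ acts on $\Phi$.

\begin{prop} \label{relation}
If $\Phi$ is $\Or(\widehat{L})$-invariant, then the coefficient of $q^{1}$ in $R(\Phi,\delta')$ vanishes.
\end{prop}

\begin{proof}
Let $\overline{Y}''$ be the complete modular curve. The product $\Sigma=X_{W}\times Y'\times\overline{Y}''$ maps to the partial compactification of $X_{\widetilde{W}}$ by degenerations of torus rank one. Pull back the closure of $P(m,\Phi)$ to $\Sigma$, and push it forward to a class $C(m,\Phi)$ on $X_{W}\times Y'$. Represent $\delta'$ by a divisor of degree zero on $Y'$, and take the corresponding combination $C(m,\Phi)_{*}\delta'$ of restrictions to fibers. This operation kills the classes pulled back from $X_{W}$, which we call negligible. We claim that $\sum_{m}C(m,\Phi)_{*}\delta'\cdot q^{m}$ is a fixed non-zero multiple of $R(\Phi,\delta')$.

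Let $\Pi$ be the image of $(x,x',x'')$. In the interior, $D_{\Pi}$ meets $\Sigma$ where $x$, $x'$, and $x''$ are all morphisms of Hodge structures. The intersection is clean, since both submanifolds are totally geodesic.

Near the boundary divisor of a line $l\subseteq H''$, use the Siegel coordinates $(\tau_{3},\zeta,e^{2\pi i\tau''/N})$, with $\tau_{3}\in\HH_{W\oplus H'}$ and $\zeta\in\CC^{3}$. The variety $\Sigma$ lies in $\zeta=0$. The closure of $D_{\Pi}$ reaches this divisor only if $l\subseteq\Pi^{\perp}$ or $l\subseteq\Pi$. In the first case its equations say that $(x,x')$ defines an elliptic curve in the abelian threefold, and that the corresponding component of $\zeta$ is the rational period given by $x''\in\Hom(H,l)$. In the second case they say that $\zeta$ is a rational period, which is zero only for $\Pi=H''$. So the closure is smooth there, and it meets $\Sigma$ at the boundary only if $x''=0$ or $\Pi=H''$. The equations do not involve $\tau''$, so the intersection remains clean, and it has no component inside the boundary.

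We may therefore apply the excess intersection formula. Recall that the Hodge bundle is rationally trivial on an open modular curve. There are four kinds of components.
\begin{itemize}
\item If $x=0$, the contribution is a polynomial in the Hodge classes of $X_{W}$, so it is negligible.
\item If $x'=0$, the component is a product with $Y'$, and its contribution is negligible.
\item If $x,x',x''$ are all non-zero, the intersection is transversal. Pushing forward along $Y''$ counts the $x''$ modulo the group of $Y''$, which gives the integral in $E(\varphi'')$.
\item If only $x''$ is zero, the component is a product with $\overline{Y}''$. Rationally, its excess bundle is the dual of the Hodge bundle of $\overline{Y}''$. This gives the factor $-\varphi''(0)/24$.
\end{itemize}
In the last two cases the pairs $(x,x')$ give the composition of the correspondences $Z(Q(x'),\varphi')$ and $Z(Q(x),\varphi)$. The claim follows.

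By Lemma \ref{howe}, it remains to show that $C(1,\varphi_{M})$ is negligible. By Lemma \ref{A4}, the closure of $\cA_{1}\times\cA_{3}$ is the sum of a polynomial in the $\lambda_{i}$ and a class on the boundary. The polynomial contributes a negligible class. The boundary class comes from a class of codimension 2 on the universal abelian threefold, and each cusp of $\overline{Y}''$ maps $X_{W}\times Y'$ to a torsion section of that family. Torsion sections have the same rational Chow class as the zero section. So the contribution is pulled back from $\CH^{2}(\cA_{3})$, which is spanned by $\lambda_{1}^{2}$ by van der Geer \cite{G2}. It is negligible as well, and this proves the proposition.
\end{proof}

\section{Hilbert Modularity \label{HilbMod}}

We first show that the products $\theta\cdot E$ give all cusp forms of weight 4. Let $\mathcal{C}$ be the direct limit of the groups $\CH_{0}$ of the open adelic modular curves for $\GL_{2}$. By the Manin--Drinfeld theorem these groups come from the Jacobians. So $\mathcal{C}$ is a direct sum of irreducible $\GL_{2}(\Af)$-modules, each belonging to a cusp form of weight 2. For $\delta\in\mathcal{C}$, let $\delta(g)\in\CH_{0}(Y)$ be the restriction of $g\delta$ to the identity component. For an adelic modular form $h$, let $h(g)$ be its $q$-expansion at $g\in\GL_{2}(\Af)$. We put $\theta(\varphi',\delta)=\theta(\varphi',\delta(1))$.

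The Weil representation extends to similitudes in the usual way. An element of $\GO(U)(\Af)$ acts together with a matrix $\operatorname{diag}(a,1)$ on $H'$, on $H''$, and on $\mathcal{C}$, where $a$ compensates its multiplier. We use two classical facts, in which we suppress powers of $|\det|$.
\begin{itemize}
\item \emph{Shimizu's theta lift} (\cite[\S1]{JL}, \cite{Shi}). Let $\rho\subseteq\mathcal{C}$ be irreducible. There is a cuspidal representation $\sigma$ of weight 2 such that the functions $(g_{1},g_{2})\mapsto\theta((g_{1},g_{2})\xi)$, for $\xi\in\cS(V_{H'})\otimes\rho$, form the span of the functions $\delta(g_{1})f(g_{2})$ with $\delta\in\rho$ and $f\in\sigma$. The lift is a product of local maps, which are non-zero on unramified data.
\item \emph{The Siegel--Weil formula.} The series $E((g_{1},g_{2})\varphi'')$ does not depend on $g_{1}$. It is the holomorphic part, at $g_{2}$, of an Eisenstein series of weight 2 for $\operatorname{Ind}(|\cdot|^{1/2},|\cdot|^{-1/2})$, and all of these Eisenstein series occur.
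\end{itemize}
Let $\omega$ be the central character of $\sigma$.

\begin{lem} \label{span}
Let $\delta\in\rho$, and let $h$ be an adelic cusp form of weight $4$ and central character $\omega$, both unramified outside $S$. Then there is $\xi\in\cS(V_{H'\oplus H''})\otimes\rho$, invariant under $\Or(L_{p})$ for $p\notin S$, such that $(\theta E)(r\xi)=\delta(g_{1})h(g_{2})$ for all $r=(g_{1},g_{2})\in\SO(\widehat{L})$.
\end{lem}

\begin{proof}
Let $\mathcal{T}$ be the space of functions $r\mapsto(\theta E)(r\xi)$ on $\GSO(U)(\Af)$, where $\xi$ is invariant under $\GO(L_{p})$ for $p\notin S$. The product of $f\in\sigma$ with one of the series $E$ is a cusp form of weight 4 plus a multiple of the derivative of $f$. So $\mathcal{T}$ lies in $\rho\otimes(\sigma\oplus\bigoplus\pi)$, where $\pi$ runs over the cuspidal representations of weight 4 and central character $\omega$. It contains every product $\delta(g_{1})f(g_{2})E(g_{2})$ whose factors are unramified outside $S$.

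The space $\mathcal{T}$ is stable under $\GSO(U)(\QQ_{p})$ for $p\in S$. For $p\notin S$ it is stable under the sum of the operators $T_{p}$ of the two factors, because this sum commutes with $w_{p}$. The first of these operators is a scalar, so $\mathcal{T}$ is stable under the second. By strong multiplicity one, it suffices to show that each $\pi$ unramified outside $S$ has a non-zero component in one of the products $fE$ above.

That component is given by a Rankin--Selberg integral. Up to a non-zero constant, it is $L^{S}(1,\sigma\times\pi^{\vee})$ times local integrals at $S$, and these can be made non-zero \cite{J}. The $L$-value is non-zero by Shahidi \cite{Sha}. This proves the lemma.
\end{proof}

\begin{prop} \label{siegelq}
For $\varphi\in\cS(V_{W})$, $\delta\in\CH_{0}(Y)$, and a linear functional $l$, the formal form $\gamma\mapsto l\big(\Theta((1,\gamma)\varphi,\delta)\big)$ of weight $4$ is quasimodular.
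\end{prop}

\begin{proof}
The formulae for the Weil representation on the Borel subgroup show that this is a formal form. By linearity we may replace $\delta$ by $\delta(1)$, with $\delta$ in an irreducible $\rho\subseteq\mathcal{C}$. Fix a unimodular lattice $M\subseteq W$, and take $S$ so large that $\delta$ is unramified outside $S$. Let $\cM_{S}$ consist of the forms $f_{\varphi}$ in the statement for which $\varphi$ agrees with $\varphi_{M}$ outside $S$. We verify the hypothesis of Proposition \ref{critQ}, with $n_{0}=\prod_{p\in S}p^{2}$.

Let $h$ be a cusp form of weight 4 and level in $S$. The group $\prod_{p\in S}\{\pm1\}$ acts on $f_{\varphi}$ by $\omega$. So in $\Tr(f_{\varphi}h)$ we may assume that it acts on $h$ by $\omega$ too. Then $h$ extends to an adelic form with central character $\omega$, unramified outside $S$, which vanishes at $g\in\GL_{2}(\widehat{\ZZ})$ unless $\det g$ is a square at all $p\in S$. Take $\xi$ from Lemma \ref{span}, and let $\Phi$ be the average of $\varphi\otimes\xi$ over $\SO(\widehat{L})$. By the support condition on $h$ and the invariance under $\SL(H)(\Af)$, the series $l(R(\Phi))$ is a fixed positive multiple of $\Tr(f_{\varphi}h)$. The vector $\Phi$ is invariant under $\Or(L_{p})$ for $p\notin S$.

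For $p\in S$, let $T_{1,p}$ and $T_{2,p}$ be the Hecke operators of $\operatorname{diag}(p,p^{-1})$ in the two copies of $\SL_{2}$. They have degree $p^{2}+p$, they commute with $\SO(L_{p})$, and $w_{p}$ exchanges them. Put
\[
\Psi=\prod_{p\in S}(T_{2,p}-p^{2}-p)\,\Phi.
\]
As $R$ is invariant under $\SL(H)(\Af)$, it kills the image of $T_{1,p}-p^{2}-p$. So it kills $w\Psi$ for every non-trivial $w$ in the group generated by the $w_{p}$ with $p\in S$. Hence $R(\Psi)=R(\sum_{w}w\Psi)$, and the coefficient of $q^{1}$ in this series vanishes by Proposition \ref{relation}.

After we apply $l$, that coefficient is a fixed linear combination of the coefficients of $q^{m}$ in $\Tr(f_{\varphi}h)$ for $m\mid n_{0}$, in which $m=n_{0}$ occurs. So no sum of such traces has order exactly $n_{0}$. This proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{modthm}]
Let $l$ be a functional on $\CH_{0}(X_{\Gamma})$. Let $\cM$ be the space of formal forms $\gamma\mapsto\sum_{\nu}l(Z_{y}(\nu,\gamma\varphi))q^{\nu}$, where $\SL_{2}(F)$ acts on $\varphi$ by the Weil representation. They are regular of weight 2 and have no constant terms.

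For $\lambda\gg0$, give $W=F^{2}$ the symplectic form $\tr(\lambda\det)$. Then $V_{W}=M_{2}(F)$ with $Q(x)=\tr(\lambda\det x)$, and its Weil representation is the pullback under $\iota_{\lambda}$ of the one for $\SL_{2}(F)$. Under the modular embedding $\HH^{2}\to\HH_{W}$, the locus $D_{x}$ meets $\{y\}\times\HH^{2}$ only if $\det x\gg0$, and then transversally at $(y,xy)$. Choose a level of $Y$ whose group fixes $\varphi$; it also fixes all $\gamma\varphi$. Up to a constant, the pullback of $Z(m,\gamma\varphi)_{*}[y]$ to the Hilbert modular surface is
\[
\sum_{\tr\lambda\nu=m}Z_{y}(\nu,\gamma\varphi).
\]
By Proposition \ref{siegelq}, the space $\iota_{\lambda}^{*}\cM$ consists of quasimodular forms. The theorem now follows from Proposition \ref{critF}.
\end{proof}

\section{Vanishing of Special 0-Cycles \label{Van}}

\subsection{Hecke Eigenvalues}

Let $V$ have signature $(2,2)$ and Witt index 1. Its discriminant field $F$ is real quadratic, with character $\chi$, and $\operatorname{GSpin}(V)=\{g\in\GL_{2}(F):\det g\in\QQ^{\times}\}$. Let $\Sh_{N}$ be the open adelic Shimura variety of $\SO(V)$ of principal level $N$. Call a point $[z,g]$ \emph{special} if the negative plane of $z$ is rational. The abelian surface at such a point is isogenous to the square of a CM elliptic curve. So $z=x_{0}y$ with $x_{0}\in\GL_{2}^{+}(F)$ and $y\in\HH$. For $m$ prime to $N$, let $T(m)$ be the Hecke operator of the integral matrices of determinant $m$.

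\begin{lem} \label{eigen}
Let $Z\neq0$ be a combination of special points in $\CH_{0}(\Sh_{N})$, with $T(m)Z=t(m)Z$ for all $m$ prime to $N$. Then $t(m)=O(m^{2})$, and for large $S$ the function
\[
L^{S}(s,Z):=\zeta^{S}(2s)\sum_{(m,S)=1}t(m)m^{-s-1}
\]
is meromorphic and has no zero at $s=1$.
\end{lem}

\begin{proof}
For $g$ integral we have $T(m)[z,g]=\sum_{x}[xz,k_{m}g]$. Here $x$ runs, modulo $\Gamma(N)$, over the integral matrices of determinant $m$ that are congruent to $\operatorname{diag}(1,m)$ modulo $N$, and $k_{m}$ depends only on $m\bmod N$. By Theorem \ref{modthm}, on each residue class modulo $N$ the number $t(m)$ is the $m$th Fourier coefficient of a Hilbert cusp form of weight $(2,2)$. Hecke's bound gives $t(m)=O(m^{2})$.

Moreover, for $m$ prime to a large $S$, the function $t$ is a linear combination of multiplicative functions $t_{j}(m)=\chi_{j}(m)a_{j}(m\OO)$, where $\chi_{j}$ is a Dirichlet character and $a_{j}$ gives the eigenvalues of a Hilbert newform. After enlarging $S$, it equals one of the $t_{j}$. Otherwise we could choose pairwise coprime prime powers $m_{j}$ with $t(m_{j})\neq t_{j}(m_{j})$. The product of the operators $b(m)\mapsto b(m_{j}m)-t_{j}(m_{j})b(m)$, evaluated at $m=1$, would then kill every $t_{j}$ but not $t$.

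By Asai's identity \cite{A}, it follows that $L^{S}(s,Z)$ is a twisted Asai $L$-function, multiplied by $\zeta^{S}(2s)$ and divided by a Dirichlet $L$-function at $2s$. Asai $L$-functions have no zero at $s=1$ by Shahidi \cite{Sha}. This proves the lemma.
\end{proof}

\subsection{Hilbert Modular Surfaces}

For $\phi\in\cS(V(\Af)^{2})$, let $Z(T,\phi)\in\CH_{0}(\Sh_{N})$ be Kudla's weighted special cycles \cite{Ku1}. For singular $T$ they involve the dual $\mathcal{L}^{\vee}$ of the tautological bundle. By Borcherds \cite{Bo}, they are all combinations of special points. By \cite{BR}, the map $\phi\mapsto\sum_{T}Z(T,\phi)q^{T}$ is $\Sp_{4}(\Af)$-equivariant, with values in Chow-valued Siegel modular forms of weight 2.

A collection $\{U_{v}\}$ of local quaternary quadratic spaces with character $\chi$ is \emph{incoherent} if it does not come from a space over $\QQ$. We need three results of Kudla and Rallis \cite{KR}; see also \cite[\S2]{Ku2}.
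\begin{enumerate}
\item[(a)] If $\sigma$ is a cuspidal representation of $\Sp_{4}(\mathbb{A})$ and its standard $L$-function $L^{S}(s,\sigma\otimes\chi)$ has a pole at $s=1$, then $\sigma$ is a theta lift from a quaternary space over $\QQ$ with character $\chi$.
\item[(b)] The degenerate principal series $I(0,\chi)$ of $\Sp_{6}(\mathbb{A})$ is a direct sum of representations indexed by the collections $\{U_{v}\}$, each a quotient of $\bigotimes_{v}\cS(U_{v}^{3})$.
\item[(c)] The Siegel Eisenstein series vanishes at $s=0$ on the incoherent summands.
\end{enumerate}

\begin{lem} \label{incoh}
Let $\sigma=\bigotimes\sigma_{v}$ be an irreducible representation of $\Sp_{4}(\mathbb{A})$. Assume that its finite part is a quotient of $\cS(V(\Af)^{2})$, and that $\sigma_{\infty}$ is generated by a holomorphic vector of weight $2$. If each $\sigma_{v}$ is a quotient of $\cS(U_{v}^{2})$, then $\{U_{v}\}$ is incoherent.
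\end{lem}

\begin{proof}
By the conservation relations of Sun and Zhu \cite{SZ}, the dimensions in which $\sigma_{v}$ first occurs in two different Witt towers with the same character add up to at least 12. So $U_{p}\cong V_{p}$ for all $p$. Also $U_{\infty}$ is definite, since $\sigma_{\infty}$ is generated by the Gaussian of a definite space. A definite real quaternary space and one of signature $(2,2)$ have opposite Hasse invariants. This proves the lemma.
\end{proof}

\begin{prop} \label{singular}
The classes $Z(T,\phi)$ with $T$ singular vanish.
\end{prop}

\begin{proof}
On the class $(\mathcal{L}^{\vee})^{2}$, the operator $T(m)$ acts by its degree $\sum_{\mathfrak{a}\mid m}\Nm\mathfrak{a}$. This is not $O(m^{2})$, so the class vanishes by Lemma \ref{eigen}. Hence $Z(0,\phi)=0$ for every $\phi$.

Suppose that a functional $l$ is non-zero on some $Z(T,\phi)$ with $T$ of rank one. Consider the constant terms of the forms $\sum l(Z(T,\phi))q^{T}$ along the Klingen parabolic $\mathcal{P}$. They are not all zero, they are cuspidal on the Levi subgroup $\GL_{1}\times\SL_{2}$, and $\GL_{1}$ acts on them by $\chi|\cdot|^{2}$. As $|\cdot|^{2}$ is the square root of the modulus character, they lie in a sum of unitary induced representations $\operatorname{Ind}_{\mathcal{P}}(\chi\otimes\pi)$, with $\pi$ cuspidal of weight 2. This sum is semisimple. So one of our forms $\mathcal{F}$ has a constant term $\xi\neq0$ that generates an irreducible $\sigma$ as in Lemma \ref{incoh}.

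Let $E_{\mathcal{P}}(\xi,s)$ be the Klingen Eisenstein series and $M(s)$ its intertwining operator. Both are holomorphic at $s=0$. By the Maass--Selberg relation \cite[Ch.~IV]{HC}, the inner product of the truncation of $E_{\mathcal{P}}(\xi,s)$ at height $A$ with $\mathcal{F}$ is proportional to
\[
s^{-1}\big(\langle\xi,\xi\rangle A^{s}-\langle M(s)\xi,\xi\rangle A^{-s}\big).
\]
This has no pole at $s=0$, so $\langle M(0)\xi,\xi\rangle=\langle\xi,\xi\rangle$.

On the other hand, restrict a Siegel Eisenstein series of $\Sp_{6}$ to $\Sp_{4}\times\SL_{2}$ and integrate it against a cusp form. By the doubling method (\cite{Ga}, \cite{PR}), the result is a Klingen Eisenstein series whose section is a product of local integrals. These converge at $s=0$, because $\pi$ is tempered. The unramified ones give $L^{S}(1,\pi\otimes\chi)/L^{S}(2,\chi)\zeta^{S}(2)$. This is non-zero by \cite{Sha}, and it is finite because a form of weight 2 is not induced from a real field. At the remaining places, sections supported on the open orbit show that the local integrals are surjective.

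Thus $\operatorname{Ind}_{\mathcal{P}}(\chi\otimes\pi)$ is spanned by $\Sp_{4}$-equivariant images of $I(0,\chi)$, compatibly with the Eisenstein series. By (b) and Lemma \ref{incoh}, its $\sigma$-isotypic part comes from incoherent summands only. By (c) we get $E_{\mathcal{P}}(\xi,0)=0$. The constant term of this series is $\xi+M(0)\xi$, so $M(0)\xi=-\xi$. This contradiction proves the proposition.
\end{proof}

\begin{prop} \label{surface}
All the classes $Z(T,\phi)\in\CH_{0}(\Sh_{N})$ vanish.
\end{prop}

\begin{proof}
By Proposition \ref{singular}, the generating series are cusp forms. Suppose that one of them has a non-zero projection to an irreducible cuspidal representation $\sigma$. Then $\sigma$ is as in Lemma \ref{incoh}.

By the unramified theta correspondence of Rallis \cite{R}, for almost all $p$ the spherical Hecke algebra of $\Or(V_{p})$ acts on $\phi$ through that of $\Sp_{4}(\QQ_{p})$. So a non-zero Fourier coefficient $Z$ of the projection is an eigenvector of the $T(m)$, after enlarging $N$. The same correspondence matches the Satake parameters, and gives
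\[
L^{S}(s,\sigma\otimes\chi)=\zeta^{S}(s)L^{S}(s,Z).
\]
By Lemma \ref{eigen} this has a pole at $s=1$. Now (a) contradicts Lemma \ref{incoh}, which proves the proposition.
\end{proof}

\subsection{The General Case}

\begin{proof}[Proof of Theorem \ref{vanthm}]
Let $V$ have signature $(n,2)$, as in the theorem. Every rational negative plane $V_{2}\subseteq V$ lies in a subspace $V_{4}$ of signature $(2,2)$ and Witt index 1. For $n=2$ take $V_{4}=V$. For $n\geq3$, add to $V_{2}$ an isotropic vector of $V$. The orthogonal complement of the resulting space is definite of dimension at least 2, so it represents infinitely many square classes. Add a vector from it that makes the discriminant a non-square.

Let $T$ be positive definite. After passing to a finite cover, $Z(T,\ul{\mu})$ is the part on one component of a weighted special cycle. By \cite[\S5]{Ku1}, such a cycle is a combination of Hecke translates of Shimura varieties of groups $\SO(V_{2})$. Each of these is the pushforward of a weighted special cycle on a Shimura variety of $\SO(V_{4})$. By Proposition \ref{surface}, a multiple of $Z(T,\ul{\mu})$ is therefore a sum of divisors of functions on curves in $X$ that lie on such surfaces.

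Since $V_{4}$ has Witt index 1, the closures of these curves meet the boundary of $X^{\tor}$ only above 0-dimensional cusps. By Ma's theorem \cite{M}, the class of $Z(T,\ul{\mu})$ on $X^{\tor}$ is a multiple of $[s]$. Comparing degrees gives $Z^{\circ}(T,\ul{\mu})=0$.

Thus all non-singular coefficients of the Siegel modular form $F^{\circ}$ from \cite{BRZ} vanish. A non-zero form of degree $n$ with this property has weight less than $\frac{n}{2}$ (see \cite{Fr2}). As $F^{\circ}$ has weight $1+\frac{n}{2}$, it is zero. This proves the theorem.
\end{proof}

\appendix

\section{Rigidity of Spaces of Finite Rank \label{Rigid}}

We prove Proposition \ref{rigid}. Finite rank gives Mahler equations for the dilations by 4 and by 9. The idea of playing two such equations against each other comes from the work of Adamczewski and Bell \cite{AB} and of Sch\"afke and Singer \cite{SS}.

Take $S$ large, containing a split prime if $d=2$. Let $\cE$ be the $\FF_{S}$-span of the given space, with a basis $e$ of regular forms. Let $\cK$ be the field of functions generated by $\FF_{S}$ and all $q^{\nu}$ with $\nu\in F$. The upper triangular subgroup of $\SL_{2}(\OO_{S})$ acts semilinearly on $\cK\otimes_{\FF_{S}}\cE$, and every vector is fixed by a lattice of translations. For $p\in S$, let $\delta_{p}$ be the diagonal element that acts on $\cK$ by $z\mapsto p^{2}z$.

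If $d=2$, order $F$ lexicographically by $(\tr\nu,\tr\nu\sqrt{D})$. In both cases the leading exponent is a valuation on $\cK$ with residue field $\CC$. Let $\mathfrak{o}$ be its valuation ring.

\begin{lem} \label{lattice}
There is a basis of $\cK\otimes\cE$ in which the matrix of $\delta_{2}$ is invertible over $\mathfrak{o}$.
\end{lem}

\begin{proof}
Let $v$ be the valuation of $\cK$ given by the trace of the leading exponent. Extend it to $\cK\otimes\cE$ by taking the minimum over the coordinates in the basis $e$, and let $\Lambda$ be a lattice fixing $e$. As $v\circ\delta_{2}-4v$ is bounded, the limit $v_{\infty}=\lim4^{-i}v\circ\delta_{2}^{i}$ exists. It is the only extension at bounded distance from $v$ that satisfies $v_{\infty}\circ\delta_{2}=4v_{\infty}$. Since $\delta_{2}$ and $\delta_{3}$ commute, we also have $v_{\infty}=\lim9^{-i}v\circ\delta_{3}^{i}$.

Let $b$ be a vector fixed by $N\Lambda$. The function $v\circ\delta_{2}^{i}$ is invariant under $4^{i}\Lambda$, so the elements of odd order in $\Lambda/N\Lambda$ do not change $v_{\infty}(b)$. Likewise, neither do those of order prime to 3. Hence $v_{\infty}$ is $\Lambda$-invariant. Write $b=\sum q^{\nu}b_{\nu}$ according to the characters of $\Lambda/N\Lambda$, with each $b_{\nu}$ fixed by $\Lambda$. The invariance gives $v_{\infty}(b)=\min v_{\infty}(q^{\nu}b_{\nu})$.

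On $\cK^{\Lambda}$ the valuation $v$ is discrete, so $\cK^{\Lambda}e$ has a basis that is orthogonal for $v_{\infty}$. By the last formula it stays orthogonal over $\cK$. The values of $v_{\infty}$ on it form a finite set modulo $\QQ$ that is stable under multiplication by 4, so they are rational. Multiplying by monomials, we get an orthonormal basis. The lattice that it spans is stable under $\Lambda$, $\delta_{2}^{\pm1}$, and $\delta_{3}^{\pm1}$.

This settles $d=1$. For $d=2$, reduce this lattice to the residue field of $v$, which is generated by the $q^{\nu}$ with $\tr\nu=0$. Repeat the argument there with the valuation $\tr\nu\sqrt{D}$, and lift the resulting basis. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rigid}]
Let $b$ be the basis from Lemma \ref{lattice}, written as a column, so that $\delta_{2}b=Ab$. Let $\Lambda$ be a lattice fixing $b$ and $A$. Choose monomials $t_{1},\dots,t_{d}$ with positive, linearly independent exponents, such that the following hold. The series $e(1)$ lie in $\CC[[t]]$. The entries of $A$ are convergent power series in $t$. The entries of the change of basis between $e$ and $b$ are monomials times such series. For $d=2$ this is achieved by taking $t_{2}$ with exponent of trace zero and dividing $t_{1}$ by a high power of $t_{2}$.

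The constant term $A_{0}$ of $A$ is invertible. So
\[
\Psi(z)=\lim_{i\to\infty}A_{0}^{-i}A(4^{i-1}z)\cdots A(4z)A(z)
\]
is an invertible convergent power series on a tube $\mathcal{T}=\{|t_{j}|<\varepsilon\}\subseteq\HH^{d}$. The basis $\tilde{b}=\Psi b=\lim A_{0}^{-i}\delta_{2}^{i}b$ satisfies $\delta_{2}\tilde{b}=A_{0}\tilde{b}$, and it is fixed by the dense group of translations $\Lambda[1/2]$.

\emph{Convergence.} The exponents in the formal series $\Psi b(1)$ lie in a lattice, and they form a set that is stable under division by 4. So this series is constant, and $e(1)$ converges absolutely on $\mathcal{T}$. For $d=2$, convexity and invariance under a group of units extend the convergence to a neighborhood of the cusp. As $e(1)(z)$ and $e(1)(4z)$ are related by an invertible matrix over $\FF_{S}$, the series $e(1)$ extend meromorphically to $\HH^{d}$. Since $S$ is arbitrary and $f(\gamma)=(\gamma f)(1)$, this proves the first assertion.

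Write $\Sigma_{f}(x,z)$ for the left hand side of \eqref{poly}. It depends on $\gamma$ only through $x\in\mathbb{P}^{1}(F)$. The map $f\mapsto\Sigma_{f}$ is $\FF_{S}$-linear, and it is equivariant for the action on both $x$ and $z$. We extend it linearly over the meromorphic functions on $\mathcal{T}$.

\emph{Dependence on $x$.} Let $\beta$ be upper triangular, with $\beta\mathcal{T}$ meeting $\mathcal{T}$. The matrix of $\beta$ in the basis $\tilde{b}$ is invariant under a dense group of translations, so it is constant. In particular, we may assume that $\OO_{S}$ acts on the entries of $\tilde{b}$ by characters of the torsion group $\OO_{S}/\Lambda[1/2]$. Each $\delta_{p}$ permutes these characters, so their orders are finite and prime to $S$. Thus
\[
\Sigma_{\tilde{b}_{i}}(x,z)=\kappa_{i}(x)s_{i}(z-x)\qquad(x\in\OO_{S}),
\]
where $\kappa_{i}$ is such a character and $s_{i}=\Sigma_{\tilde{b}_{i}}(0,\cdot)$.

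The span of the $s_{i}$ is stable under dilation by the squares of $S$-units near 1. Squares of $S$-units are dense in $\RR_{>0}^{d}$, so this span is stable under the operators $z_{j}\partial/\partial z_{j}$. Therefore $\Sigma_{f}$ is a finite sum
\begin{equation} \label{logs}
\Sigma_{f}(x,z)=\sum c_{\kappa,\alpha,r}(z)\,\kappa(x)\prod_{j}(z_{j}-x_{j})^{\alpha_{j}}\log^{r_{j}}(z_{j}-x_{j})\qquad(x\in\OO_{S},\ z\in\mathcal{T}).
\end{equation}
The functions of $x$ that appear here are linearly independent. So the expression is unique, and interpolation in $x$ extends its coefficients meromorphically to $\HH^{d}$. Comparing with a larger $S$, we see that the orders of the $\kappa$ are prime to every prime. Hence $\kappa=1$, and \eqref{logs} holds for all $x\in F$.

\emph{The exponents.} The translate of $f$ by $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ satisfies the same hypothesis as $f$. So $\Sigma_{f}(-1/x,-1/z)$ also has the shape \eqref{logs}, and it is real-analytic in $x$ at $x_{j}=0$. The inverse of $1/x_{j}-1/z_{j}$ is a local coordinate there. It follows that only terms with $r_{j}=0$ and $\alpha_{j}\in\ZZ_{\leq0}$ occur. This is \eqref{poly} for $x\in F$, and the case $x=\infty$ follows from the same translate.

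Finally, let $F=\QQ$. By construction the $c_{a}$ are meromorphic at the cusp $\infty$, and the same holds for all translates of $f$. Rewriting \eqref{poly} as a polynomial in $\Sigma_{E_{2}}=E_{2}(\tau)+\frac{6}{\pi i(\tau-x)}$ gives coefficients that are meromorphic modular forms. This proves the proposition.
\end{proof}

\end{document}
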